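\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\pE}{\widetilde{\mathrm{E}}}
\newcommand{\ok}{\mathit{ok}}
\newcommand{\ext}{\mathit{ext}}
\newcommand{\bit}{\mathit{bit}}

\title{A Dichotomy for the Complexity of Proof Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The efficiency of resolution depends on which clauses it chooses to
resolve. On arbitrary formulae, staying within a polynomial of the optimal
choices is known to be NP-hard. This paper determines for which kinds of
constraints it is possible. Assuming $\mathrm{P}\ne\mathrm{NP}$, resolution
is automatizable on the instances of a finite constraint language if and
only if the language has bounded width. The same boundary holds for
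Sherali--Adams and sum-of-squares. For every other language and every
constant $\kappa$, it is NP-hard to tell instances with a resolution
refutation of size $N$ from instances with no sum-of-squares or resolution
refutation of size $N^\kappa$. In particular, finding short proofs is
NP-hard on systems of linear equations modulo two, whose satisfiability is
decidable in polynomial time.
\end{abstract}

\section{Introduction}

A resolution prover has to decide, at every step, which pair of clauses to
combine. Liberatore~\cite{libe} proved that making such choices optimally
is hard, both for DPLL and for regular resolution. For the running time of
a prover, however, exact optimality matters less than staying close to it.
A proof system is \emph{automatizable}~\cite{bpr} if refutations can be
found in time polynomial in the size of the formula and of its smallest
refutation. Alekhnovich and Razborov~\cite{ar} showed that resolution is
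not automatizable unless W[P] is tractable, and Atserias and
M\"uller~\cite{am} showed that automatizing it is NP-hard.

These results concern arbitrary formulae. The formulae met in an
application are built from a few fixed kinds of constraints, that is, from
a constraint language. For some languages, such as Horn clauses and binary
clauses, local consistency decides satisfiability and yields a short
refutation. They are the languages of \emph{bounded width}. Every other
language has instances that require exponential refutations~\cite{ao}, but
this does not say whether short refutations can be found when they exist.

In this paper we prove that they cannot. For every finite language without
bounded width, over any finite domain, approximating the size of the
optimal refutation within any polynomial is NP-hard. This holds for
resolution, Sherali--Adams and sum-of-squares. Unless
$\mathrm{P}=\mathrm{NP}$, each of them is therefore automatizable on a
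language exactly when the language has bounded width.

The central case is that of linear equations modulo a prime. The
refutation statements used in~\cite{am} are not available there, because
linear equations cannot express arbitrary clauses. Nor is it enough to hide
a refutation of logarithmic width, since such refutations can be found in
quasi-polynomial time. We place the hardness in the \emph{length} of narrow
refutations. A monotone circuit is first turned into a large linear system,
made of many translated copies of a small one. Few copies are needed for a
refutation if a given formula is satisfiable, and many otherwise. The copies
are then folded onto each other by a Reed--Solomon code. The folded system
is small, but a narrow refutation of it still has to go through the copies
one by one.

Section~\ref{prelim} contains the definitions and a lemma on monotone
circuits. Section~\ref{gauss} proves hardness for Gaussian refutations.
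Section~\ref{res} carries it over to resolution and sum-of-squares on every
language. Section~\ref{concl} compares results and methods with earlier
work.

\section{Preliminaries}\label{prelim}

\subsection{Constraint Languages}

A \emph{language} $\Gamma$ is a finite set of relations over a finite
domain $D$. An instance is a set of constraints $R(v_1,\ldots,v_n)$ with
$R\in\Gamma$, where variables may repeat.

An \emph{encoding} fixes an injective code of $D$ by bit strings of equal
length, and gives each variable its own Boolean variables to hold a
codeword. For each variable it has clauses allowing exactly the codewords.
For each constraint it has clauses, over the bits of its variables, that
allow a tuple of codewords exactly when it satisfies the constraint. The
direct, logarithmic and order encodings are examples. We fix any encoding,
and write $F(I)$ for the formula that encodes an instance $I$.

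The $k$-consistency procedure starts from all assignments to at most $k$
variables that violate no constraint. It repeatedly deletes an assignment
if one of its restrictions is missing, or if it has fewer than $k$
variables and no remaining extension to some further variable. The language
has \emph{bounded width} if, for some $k$ at least its maximum arity, this
procedure leaves no assignment on every unsatisfiable instance.

A \emph{pp-formula} over $\Gamma$ is an existentially quantified
conjunction of constraints and equalities. A language without bounded width
pp-constructs the ternary linear equations modulo some prime. This is the
theorem of Barto and Kozik~\cite{bk}, in the terminology of~\cite{bop}; see
the survey~\cite{bkw}. Since longer equations are pp-definable from ternary
ones, it can be stated as follows.

\begin{theorem}[\cite{bk,bop,bkw}]\label{pp}
If $\Gamma$ does not have bounded width, there are a prime $p$, an integer
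$\delta$, and maps $\mathrm{enc}:\F_p\to D^\delta$ and
$\mathrm{dec}:D^\delta\to\F_p$ with the following property. Every linear
equation $\varepsilon$ over $\F_p$ has a pp-formula $\psi_\varepsilon$ over
$\Gamma$, with $\delta$ free variables for each variable of $\varepsilon$,
such that $\mathrm{enc}$ maps solutions of $\varepsilon$ to solutions of
$\psi_\varepsilon$, and $\mathrm{dec}$ maps solutions of $\psi_\varepsilon$
to solutions of $\varepsilon$.
\end{theorem}

\subsection{Proof Systems}

Resolution derives $C\vee C'$ from $C\vee x$ and $C'\vee\neg x$. The size
of a refutation is its number of clauses. We use implicational
completeness: if a clause follows from a set of clauses on $v$ variables,
one of its subclauses has a derivation of size $2^{O(v)}$.

A \emph{term} is a product of literals. The term $m_C$ is the product of
the negations of the literals of $C$; it equals $1$ exactly when $C$ is
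false. A \emph{sum-of-squares} refutation of $F$ is an identity
\begin{equation}\label{sos}
\sum_i q_i^2+\sum_{C\in F}r_C\,m_C=-1
\end{equation}
modulo the axioms $x^2=x$ and $x+\bar x=1$, where $q_i$ and $r_C$ are real
linear combinations of terms. Its size is its length when so written. Our
lower bound only counts the distinct terms in the $q_i$ and $r_C$.
Sherali--Adams uses nonnegative multiples of terms in place of squares, and
is a special case. A resolution refutation can be translated into both
systems in polynomial time~\cite{aln}.

A \emph{Gaussian derivation} from a system of linear equations is a
sequence of equations, called lines. Each line belongs to the system or is
a linear combination of at most two earlier lines. Its \emph{length} is the
number of lines, and its \emph{width} is the largest number of variables in
a line. It is a refutation if it ends with $0=1$.

\subsection{The Decision Problem}

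For a language $\Gamma$ and a constant $\kappa\geq1$, we study the
following promise problem.

\begin{description}
\item[\textsc{Name:}] Gap proof size, GPS$(\Gamma,\kappa)$
\item[\textsc{Instance:}] An instance $I$ of $\Gamma$, and a number $N$ in
unary, at least the size of $F(I)$;
\item[\textsc{Question:}] Does $F(I)$ have a resolution refutation of size
at most $N$, or does it have neither a resolution nor a sum-of-squares
refutation of size at most $N^\kappa$?
\end{description}

All reductions start from the satisfiability of a formula $\varphi$ of size
$n$. We assume that $\varphi$ has exactly $n$ variables, some possibly
unused, and that $n$ is larger than a suitable constant.

\subsection{A Gap for Monotone Circuits}

A monotone circuit \emph{accepts} a set of its inputs if it evaluates to
true when exactly these inputs are true. Gates have at most two arguments,
and constants are allowed.

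\begin{lemma}\label{circuit}
Let $c\geq 1$ be a constant integer and $t=n^6$. From $\varphi$ one can
build in polynomial time a monotone circuit that accepts some set of at
most $t$ inputs if $\varphi$ is satisfiable, and accepts no set of at most
$t^c$ inputs otherwise.
\end{lemma}

\begin{proof}
Let $K=2t^c+1$. We use the expanders of Guruswami, Umans and
Vadhan~\cite{guv}, with their parameters $\alpha=1$ and $\varepsilon=1/2$.
They give a bipartite graph with $2^{n+1}$ left vertices, left degree
$\Delta=O(n^4)$ and at most $\Delta^2K^2$ right vertices. Neighbors are
computable in polynomial time, and any $K$ left vertices have at least
$K\Delta/2>t^c$ neighbors. We regard the binary strings of length at most
$n$ as left vertices. The inputs of the circuit are the right vertices.

Given a set $Z$ of inputs, a string \emph{passes} if all its neighbors are
in $Z$. It is \emph{viable} if all its nonempty prefixes pass. For each
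length $i$ and bit $b$, a monotone circuit $\mathit{Pass}_{i,b}$ of
polynomial size decides whether $wb$ passes, given the inputs and the
$2(i-1)$ literals of $w\in\{0,1\}^{i-1}$. To obtain it, compute the
neighbors of $wb$ and push all negations to the bits of $w$.

Let $P$ be a prime with $nK^2<P\leq 2nK^2$. For $z\in\F_P$, the hash of $w$
is $\sum_jw_jz^j$. For each $z$ we build gates $\ok(i,h)$ and
$\bit(i,h,j,b)$. They are meant to say that a viable string of length $i$
has hash $h$, and that such a string has $b$ in position $j$. The gate
$\ok(0,h)$ is true only for $h=0$. For $i\geq1$ and $j<i$,
\begin{align*}
\ext(i,h,b)&=\ok(i-1,h)\wedge
 \mathit{Pass}_{i,b}(\bit(i-1,h,\cdot,\cdot)),\\
\ok(i,h)&=\textstyle\bigvee_b\ext(i,h-bz^i,b),\\
\bit(i,h,i,b)&=\ext(i,h-bz^i,b),\\
\bit(i,h,j,b')&=\textstyle\bigvee_b
 \big(\ext(i,h-bz^i,b)\wedge\bit(i-1,h-bz^i,j,b')\big).
\end{align*}
The output is
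$\bigwedge_z\bigvee_h\big(\ok(n,h)\wedge\varphi(\bit(n,h,\cdot,\cdot))\big)$,
where $\varphi$ is read as a monotone function of its literals.

If $w$ satisfies $\varphi$, let $Z$ consist of the at most
$n\Delta\leq t$ neighbors of its nonempty prefixes. By monotonicity, the
gates that describe these prefixes are true for every $z$, and $Z$ is
accepted.

Now let $\varphi$ be unsatisfiable and $|Z|\leq t^c$. At most $K$ strings
are viable. Two distinct strings of equal length have the same hash for at
most $n$ values of $z$. For some $z$, therefore, viable strings of equal
length have distinct hashes. For this $z$, induction on $i$ shows that all
gates $\ok$ and $\bit$ have their intended values. Hence $\varphi$ is only
evaluated on actual assignments, and $Z$ is not accepted.
\end{proof}

\section{Gaussian Refutations}\label{gauss}

Fix a prime $p$ and positive integers $c$ and $\gamma$. In this section,
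the constants hidden by $O(\cdot)$ may depend on them. Let the circuit of
Lemma~\ref{circuit} have output $o$ and $G$ gates, inputs included. By
adding unused gates we assume $G\geq t$. Set
\[
k=\lceil\log_tG\rceil,\qquad d=\lceil\log_2G\rceil,\qquad
\omega=64\gamma^2,\qquad r=4\omega+1,
\]
and let $q$ be the least power of $p$ with $q\geq G$. Then $k=O(1)$ and
$G\leq t^k\leq G^2$, while $d$ grows with $n$. We identify the inputs of
the circuit with distinct elements of $\F_q$.

Let $\K$ be the algebraic closure of $\F_q(X)$. Its elements are called
\emph{contexts}. A context is \emph{plain} if it is a polynomial of
$\F_q[X]$ of degree less than $k$.

\subsection{The Unfolded System}

We first substitute the circuit into its own inputs $k$ times. An
\emph{atom} is a triple $(v,h,\sigma)$ of a gate $v$, a level
$0\leq h\leq k$ and a context $\sigma$. The Horn rules of context $\sigma$
are the following.
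\begin{enumerate}
\item For $h<k$, the rules that evaluate the circuit on the atoms
$(\cdot,h,\sigma)$. An AND gate follows from the set of its arguments, an
OR gate from each argument, and the constant true from the empty body.
\item For $h<k$ and each input $i$, the rule
$(i,h,\sigma)\leftarrow(o,h+1,\sigma+iX^h)$.
\item The rule with head $(o,k,\sigma)$ and empty body.
\item The \emph{goal} $\bot\leftarrow(o,0,\sigma)$.
\end{enumerate}
Rules that differ only in $\sigma$ have the same \emph{type}. There are
$O(G)$ types.

\begin{lemma}\label{horn}
If $\varphi$ is satisfiable, $\bot$ can be derived by rules of at most
$2G^2$ contexts, all plain. Otherwise, every derivation of $\bot$ uses
rules of more than $G^c$ contexts.
\end{lemma}

\begin{proof}
If $Z$ is accepted and $|Z|\leq t$, use at level $h$ the contexts
$\sum_{j<h}i_jX^j$ with all $i_j\in Z$. In total they are at most
$2t^k\leq2G^2$.

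Let $\varphi$ be unsatisfiable. A derivation of $(o,h,\sigma)$ with $h<k$
derives $(i,h,\sigma)$ for an accepted set of inputs $i$. It thus derives
$(o,h+1,\sigma+iX^h)$ for more than $t^c$ values of $i$. Starting from
$(o,0,\sigma)$, we obtain more than $t^{ck}\geq G^c$ distinct contexts
$\sigma+\sum_{h<k}i_hX^h$ in which the third rule is used.
\end{proof}

We now express the rules by linear equations. An equation can be used in
any direction, while a rule goes from body to head. We therefore make each
equation involve many variables of its body.

For a prime $Q>r$, call the elements of $\{1,\ldots,r\}\times\F_Q$
\emph{points}, and the $Q^2$ sets $\{(i,\alpha i+\beta):1\leq i\leq r\}$
\emph{transversals}. Two distinct transversals share at most one point.
With a suitable $Q=O(G)$, we can give each pair of a rule type and a point
its own transversal.

Each atom $u$ has a variable $x_{u,\pi}$ for every point $\pi$. Given a
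rule and a point $\pi$, let $B$ be the transversal of this pair, and form
the equation
\[
\sum_{u\in\mathrm{body}}\ \sum_{\pi'\in B}x_{u,\pi'}-x_{\mathrm{head},\pi}=0 .
\]
For the goal we use a single point $\pi$, and the equation says that the
double sum equals $1$. Each such equation $\sum_{i=1}^la_iv_i=b$, with the
head last, is replaced by a \emph{chain} of short equations on new partial
sums $s_1,\ldots,s_l$:
\[
a_1v_1-s_1=0,\qquad s_{i-1}+a_iv_i-s_i=0\quad(1<i\leq l),\qquad s_l=b .
\]
The chain and its partial sums have the context of the rule.

The \emph{unfolded system} $U$ consists of all chains. It is invariant
under translation of contexts. Its variables can be written $x_g(\sigma)$
and its equations
\begin{equation}\label{unfolded}
e(\sigma):\qquad\sum_ia_{e,i}\,x_{g_{e,i}}(\sigma+\tau_{e,i})=b_e ,
\end{equation}
where $g$ and $e$ range over sets of $O(G^2)$ types. Each sum has one to
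three variables, of distinct types. The coefficients are in $\F_p$, and the
$\tau_{e,i}$ are plain.

\begin{lemma}\label{unfold}
If $\varphi$ is satisfiable, $U$ has a Gaussian refutation over $\F_p$ of
width three and length $O(G^4)$ that only involves plain contexts.

Let $\varphi$ be unsatisfiable. Consider a sequence of equations over $\K$
that ends with $0=1$. Suppose that each has at most $\omega$ variables, and
is a linear combination of at most two earlier ones and at most $\omega$
equations of $U$. Then the equations of $U$ used have more than $G^c$
contexts.
\end{lemma}

\begin{proof}
For the first claim, follow the derivation of Lemma~\ref{horn}. Derive
$x_{u,\pi}=0$ for each derived atom $u$ and each $\pi$, going along the
chains. The goal chain then gives $0=1$. Each of the $O(G^2)$ equations in
each of the $2G^2$ contexts costs $O(1)$ lines.

For the second claim, let $\mathcal X$ be the set of contexts used. Call an
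atom \emph{known} if it can be derived by rules with context in
$\mathcal X$. By Lemma~\ref{horn}, it suffices to show that $\bot$ can be
so derived. Suppose that it cannot.

A chain with context in $\mathcal X$ is \emph{live} if its body has an
unknown atom. The goal chains with context in $\mathcal X$ are all live.
The chains with context in $\mathcal X$ that are not live have known body
and known head. Set to zero their partial sums and all variables of known
atoms. Their equations become $0=0$, and no equation of the sequence gains
a variable.

We show by induction that each equation $E$ of the sequence is now a
combination of equations from at most $\omega$ live chains, each of which
has a partial sum occurring in $E$. By the induction hypothesis, $E$ is a
combination of equations from at most $3\omega$ live chains. Discard the
chains whose multipliers are all zero.

Suppose that a remaining chain has no partial sum occurring in $E$. Its
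equations then all have the same nonzero multiplier. This chain contains
$r$ variables of an unknown body atom $u$, which form a transversal. Any
other chain contains at most one of them: either $u$ is its head, or it
meets $u$ in a different transversal, or it does not meet $u$. At least
$r-3\omega>\omega$ of these variables therefore occur in $E$, which is
impossible. So each remaining chain has a partial sum in $E$, and there are
at most $\omega$ of them.

The last equation has no variables. It is therefore the empty combination
$0=0$, a contradiction.
\end{proof}

\subsection{The Code}

Let $T=3\omega$, and fix distinct $\theta_1,\ldots,\theta_d\in\F_q$. Since
$n$ is large,
\begin{equation}\label{large}
(8\gamma+1)\,Tk\leq d/2 .
\end{equation}
A \emph{row} is a pair $(j,a)$ with $1\leq j\leq d$ and $a\in\F_q$. We
consider vectors $\lambda$ over $\F_p$ indexed by rows, and write
$|\lambda|$ for the number of nonzero entries. The linear code $\C$
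consists of those $\lambda$ for which there are polynomials
$m_0,\ldots,m_T\in\F_q[X]$, with $\deg m_i\leq ik$, such that
\[
\sum_{a\in\F_q}\lambda(j,a)\,a^i=m_i(\theta_j)
\qquad\mbox{for all $i$ and $j$},
\]
where $0^0=1$. These polynomials are unique by~(\ref{large}), and $m_0$ is
a constant in $\F_p$. Put
\[
M(\lambda)=\sum_{i=0}^Tm_iY^{-i-1}.
\]
This is linear in $\lambda$. Rational functions of $Y$ are expanded in
powers of $1/Y$, and $O(Y^{-i})$ denotes a series with no exponent above
$-i$.

For a plain $\sigma$, the vector with ones exactly in the rows
$(j,\sigma(\theta_j))$ belongs to $\C$, with $m_i=\sigma^i$. Its series
$M$ is the beginning of $1/(Y-\sigma)$. We shall recover contexts from
arbitrary sparse codewords as poles. For a plain $\tau$, let
$\lambda^{+\tau}$ be obtained by moving each entry from $(j,a)$ to
$(j,a+\tau(\theta_j))$.

\begin{lemma}\label{code}
Let $\lambda\in\C$ and let $\tau$ be plain.
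\begin{enumerate}
\item $\lambda^{+\tau}\in\C$ and
$M(\lambda^{+\tau})(Y)=M(\lambda)(Y-\tau)+O(Y^{-T-2})$.
\item If $M(\lambda)\neq0$, then $|\lambda|\geq d/2$.
\item If $|\lambda|\leq4\gamma d$, there is a rational function
$R(\lambda)\in\K(Y)$, with denominator of degree at most $8\gamma$, such
that $R(\lambda)=M(\lambda)+O(Y^{-T+8\gamma-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomials of $\lambda^{+\tau}$ are
$\sum_{l\leq i}\binom il\tau^{i-l}m_l$, of degree at most $ik$. Together
with $(Y-\tau)^{-l-1}=\sum_{i\geq l}\binom il\tau^{i-l}Y^{-i-1}$, this
gives the first claim. A nonzero $m_i$ has at most $Tk\leq d/2$ roots,
which gives the second.

For the third, let $s=8\gamma$. Consider the matrix $(m_{i+l})$ with
$0\leq i\leq T-s$ and $0\leq l\leq s$. For more than $d/2$ indices $j$, at
most $s$ entries $\lambda(j,a)$ are nonzero. At such a $\theta_j$ the matrix
evaluates to $\sum_a\lambda(j,a)(a^ia^l)_{i,l}$, which has rank at most
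$s$. Each minor of order $s+1$ has degree at most $d/2$ by~(\ref{large}),
and more than $d/2$ roots. All these minors are therefore zero.

The columns are thus dependent over $\F_q(X)$: there is a nonzero
$B(Y)=\sum_{l\leq s}B_lY^l$ with $\sum_lB_lm_{i+l}=0$ for
$0\leq i\leq T-s$. This says that $B\cdot M(\lambda)=B'+O(Y^{-T+s-2})$ for
a polynomial $B'$ in $Y$. Take $R(\lambda)=B'/B$.
\end{proof}

We fix one such $R(\lambda)$ for each $\lambda$, with $R(\lambda)=0$ when
$M(\lambda)=0$. The \emph{residue} $\mathrm{Res}_\sigma R$ is the
coefficient of $1/(Y-\sigma)$ in the partial fraction expansion of $R$ over
$\K$. Comparing the coefficients of $Y^{-1}$ gives
\begin{equation}\label{residues}
\sum_{\sigma\in\K}\mathrm{Res}_\sigma R(\lambda)=m_0(\lambda).
\end{equation}

\subsection{The Folded System}

Let $H_1,\ldots,H_\nu$ be a basis of the parity checks of $\C$, so that
$\nu\leq dq$. It is computable in polynomial time by linear algebra over
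$\F_p$. Extend it periodically by $H_{s+\nu}=H_s$. Put $W=\gamma d$ and
$L=(W+1)\nu$. The indices $1,\ldots,L$ split into $W+1$ consecutive
\emph{periods} of length $\nu$.

The \emph{folded system} $S$ has variables $y_{g,j,a}$, $z_{e,\rho,s}$ and
$\xi_{e,s}$. For each type $e$ of~(\ref{unfolded}) and each row
$\rho=(j,a)$, it has the following equations, numbered from $0$ to $L+1$:
\begin{align*}
\sum_ia_{e,i}\,y_{g_{e,i},\,j,\,a+\tau_{e,i}(\theta_j)}-z_{e,\rho,1}
 &=\begin{cases}b_e&\mbox{if }j=1,\\0&\mbox{otherwise,}\end{cases}\\
z_{e,\rho,s}-z_{e,\rho,s+1}+H_s(\rho)\,\xi_{e,s}&=0\qquad(1\leq s\leq L),\\
z_{e,\rho,L+1}&=0 .
\end{align*}
There are $O(G^4d^3)\leq G^5$ equations, each with one to four variables.
The system is built in time polynomial in $n$.

\begin{theorem}\label{gap}
If $\varphi$ is satisfiable, $S$ has a Gaussian refutation of width at most
$5d$ and length at most $G^6$. Otherwise, every Gaussian refutation of $S$
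of width at most $\gamma d$ has length greater than $G^c/\omega$.
\end{theorem}

\begin{proof}
Let $\varphi$ be satisfiable. In the refutation of Lemma~\ref{unfold},
replace $x_g(\sigma)$ by $\sum_jy_{g,j,\sigma(\theta_j)}$. Lines now have
at most $3d$ variables. It remains to derive the image of each $e(\sigma)$
used. Add up the equations of type $e$ in the $d$ rows
$(j,\sigma(\theta_j))$, taking first all those numbered $0$, then all those
numbered $1$, and so on. These rows form a codeword, so $\xi_{e,s}$
disappears once the $d$ equations numbered $s$ have been added. No line has
more than $4d+1$ variables, and the last is the image of $e(\sigma)$. The
total length is $O(G^4dL)\leq G^6$.

Now let $\varphi$ be unsatisfiable, and take a refutation of width at most
$W$. We \emph{unfold} each of its lines, obtaining a sequence to which
Lemma~\ref{unfold} applies.

\smallskip\noindent\emph{Multipliers.}
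The derivation expresses each line $E$ as a combination of the equations of
$S$. Let $\lambda^E_{e,s}$ be the vector, indexed by rows, of the
multipliers of the equations of type $e$ and number $s$. In $E$:
\begin{itemize}
\item the coefficient of $z_{e,\rho,s}$ is
$\lambda^E_{e,s}(\rho)-\lambda^E_{e,s-1}(\rho)$;
\item the coefficient of $\xi_{e,s}$ is
$\langle\lambda^E_{e,s},H_s\rangle$;
\item the coefficients of the variables $y_{g,\cdot,\cdot}$ form the vector
$\sum a_{e,i}(\lambda^E_{e,0})^{+\tau_{e,i}}$, where the sum is over the
pairs $(e,i)$ with $g_{e,i}=g$.
\end{itemize}
For each $e$, some period contains no $s$ such that $\xi_{e,s}$ or a
variable $z_{e,\rho,s}$ occurs in $E$. On the first such period,
$\lambda^E_{e,s}$ is constant and passes every parity check. Call its value
$\Lambda^E_e\in\C$. If $\Lambda^E_e$ and $\lambda^E_{e,0}$ differ in row
$\rho$, some $z_{e,\rho,s}$ occurs in $E$. Hence
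\begin{equation}\label{close}
\sum_e|\Lambda^E_e-\lambda^E_{e,0}|\leq W .
\end{equation}

\smallskip\noindent\emph{Unfolding a line.}
For each $g$, define the codeword
\[
V^E_g=\sum_{(e,i):\,g_{e,i}=g}a_{e,i}\,(\Lambda^E_e)^{+\tau_{e,i}} .
\]
The line $E$ has at most $W$ variables $y$, and each type $e$ has at most
three summands in~(\ref{unfolded}). Thus~(\ref{close}) gives
$\sum_g|V^E_g|\leq4W$. The unfolding of $E$ is the equation
\[
\widehat E:\qquad
\sum_g\sum_{\sigma\in\K}\big(\mathrm{Res}_\sigma R(V^E_g)\big)\,x_g(\sigma)
=\sum_eb_e\,m_0(\Lambda^E_e).
\]
By Lemma~\ref{code}, at most $8\gamma$ of the functions $R(V^E_g)$ are
nonzero, and each has at most $8\gamma$ poles. So $\widehat E$ has at most
$\omega$ variables.

Suppose that $E$ is an equation of $S$. It has a single nonzero multiplier.
If the number of $E$ lies in a period, that period is not the selected one.
All $\Lambda^E_e$ are therefore zero, and $\widehat E$ is $0=0$.

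Suppose that $E$ is $0=1$. Then $\Lambda^E_e=\lambda^E_{e,0}$ for all $e$.
So $V^E_g$ is the vector of coefficients of $y_{g,\cdot,\cdot}$ in $E$,
which is zero. The right side of $E$ is
$\sum_eb_e\sum_a\lambda^E_{e,0}(1,a)=\sum_eb_em_0(\Lambda^E_e)$. Hence
$\widehat E$ is $0=1$.

\smallskip\noindent\emph{Unfolding a step.}
Let $E=\alpha E'+\beta E''$, and put
$D_e=\Lambda^E_e-\alpha\Lambda^{E'}_e-\beta\Lambda^{E''}_e\in\C$. The
vectors $\lambda_{e,0}$ combine linearly, so three applications
of~(\ref{close}) give $\sum_e|D_e|\leq3W$. At most $6\gamma$ of the
functions $R(D_e)$ are therefore nonzero. For each $g$, consider
\[
R(V^E_g)-\alpha R(V^{E'}_g)-\beta R(V^{E''}_g)
-\sum_{(e,i):\,g_{e,i}=g}a_{e,i}\,R(D_e)(Y-\tau_{e,i}).
\]
By the linearity of $M$ and Lemma~\ref{code}, this function is
$O(Y^{-T+8\gamma-2})$. It has at most $3+18\gamma$ nonzero summands, so its
denominator has degree at most $168\gamma^2$. A nonzero rational function
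cannot vanish at infinity to an order above the degree of its denominator.
Since $T-8\gamma+2>168\gamma^2$, the function is zero.

We take its residues to compare left sides, and use~(\ref{residues}) to
compare right sides. The result is
\[
\widehat E=\alpha\widehat{E'}+\beta\widehat{E''}
+\sum_e\sum_{\sigma\in\K}\big(\mathrm{Res}_\sigma R(D_e)\big)\,e(\sigma).
\]
The double sum involves at most $6\gamma\cdot8\gamma\leq\omega$ equations
of $U$.

The unfolded lines thus satisfy the hypothesis of Lemma~\ref{unfold}. They
use more than $G^c$ contexts, and each line accounts for at most $\omega$.
\end{proof}

\section{Resolution and Sum-of-Squares}\label{res}

Let $\Gamma$ be a language without bounded width, and let $p$ be the prime
of Theorem~\ref{pp}. In this section, the constants hidden by $O(\cdot)$
depend only on $\Gamma$ and on the encoding.

Let $S$ be any system of $m$ equations over $\F_p$, each with one to four
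variables. We turn it into an instance $I(S)$ of $\Gamma$ in three steps.

\begin{enumerate}
\item Give each occurrence of a variable its own copy, and link consecutive
copies by equalities. In the resulting system $S'$, each variable occurs in
at most three equations.

\item Split each variable $x$ of $S'$ into two \emph{halves} $x^1$ and
$x^2$. Replace each equation $\sum_ia_ix_i=b$ of $S'$ by
\begin{equation}\label{halves}
\sum_ia_ix^1_i-u-u'=0,\qquad\sum_ia_ix^2_i+u+u'=b,
\end{equation}
where $u$ and $u'$ are new variables.

\item Represent each variable of these equations by $\delta$ variables over
$D$. Replace each equation $\varepsilon$ by the body of $\psi_\varepsilon$,
using new variables for the quantified ones. Remove the equality atoms by
identifying variables.
\end{enumerate}

Equalities involving a quantified variable are eliminated from
$\psi_\varepsilon$ beforehand, by substitution. The formula $F(I(S))$ has
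$O(m)$ clauses of constant width. The next two lemmas relate its
refutations to the Gaussian refutations of $S$.

\begin{lemma}\label{upper}
If $S$ has a Gaussian refutation of width $w\geq1$ and length $l$, then
$F(I(S))$ has a resolution refutation of size $lm\,2^{O(w)}$.
\end{lemma}

\begin{proof}
Read each variable of $S$ as its first copy. Each equation of $S$ then has
a derivation from $S'$ of width four and length $O(m)$. This gives a
refutation of $S'$ of width $O(w)$ and length $O(lm)$.

Express each line by clauses over the $O(w)$ bits that represent the halves
of its variables. The clauses say that these bits hold codewords, and that
the values $\mathrm{dec}(x^1)+\mathrm{dec}(x^2)$ satisfy the line. By
Theorem~\ref{pp}, the clauses of an equation of $S'$ follow from $O(1)$
clauses of the formula. The clauses of any other line follow from those of
its premises. By implicational completeness, each line costs $2^{O(w)}$
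steps. The last line is expressed by the empty clause.
\end{proof}

\begin{lemma}\label{lower}
If $F(I(S))$ has a resolution or sum-of-squares refutation of size $s$,
then $S$ has a Gaussian refutation of width $O(\log(s+m))$ and length
$O((s+m)^4)$.
\end{lemma}

\begin{proof}
The \emph{terms of the refutation} are the $m_C$ for its clauses $C$ in the
case of resolution, and the terms of the $q_i$ and $r_C$ in the case
of~(\ref{sos}). There are at most $s$ of them.

\smallskip\noindent\emph{Substitution.}
We write every variable of $I(S)$ as a function of the halves.
In~(\ref{halves}), put $u'=0$ and $u=\sum_ia_ix^1_i$. The variables that
represent $x^1$, $x^2$, $u$ and $u'$ take their values under
$\mathrm{enc}$. For the quantified variables of the first equation, choose
witnesses as functions of the $x^1_i$. For those of the second, choose
witnesses as functions of the $x^2_i$, using the solution in which $u'=0$
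and $u=b-\sum_ia_ix^2_i$. If the sums $x_i^1+x_i^2$ satisfy the equation of
$S'$, the two expressions for $u$ agree, and all constraints coming from
that equation hold.

Identified variables receive the same function. Indeed, an equality atom
may join two coordinates of the same variable of~(\ref{halves}); these
coordinates of $\mathrm{enc}$ then coincide. Otherwise it joins coordinates
of two different variables. Each equation in~(\ref{halves}) has at least
three variables, so any two of them take all pairs of values among its
solutions. Both coordinates of $\mathrm{enc}$ are then the same constant.

Every literal of $F(I(S))$ is now a function of at most four halves, all
with the same superscript. Each variable of $S'$ affects $O(1)$ literals.

\smallskip\noindent\emph{Restriction.}
Independently for each variable $x$ of $S'$, choose $i\in\{1,2\}$ and
$a\in\F_p$ uniformly, and set $x^i=a$ and $x^{3-i}=x-a$. A literal that is
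not identically $1$ becomes the constant $0$ with probability at least
$(2p)^{-4}$. Among any $w$ such literals, $\Omega(w)$ depend on pairwise
disjoint sets of variables of $S'$. A term containing them remains nonzero
with probability $2^{-\Omega(w)}$. By the union bound, some choice turns
every term of the refutation into a function of $O(\log(s+m))$ variables.
Fix this choice, and replace each copy by the variable of $S$ it comes
from.

All terms are now functions of the variables of $S$. For a clause $C$ of
the formula, $m_C$ is either identically zero, or it depends only on the
variables of one equation of $S$ and vanishes on its solutions.

\smallskip\noindent\emph{Saturation.}
The \emph{basic sets} are the sets of variables on which the terms of the
refutation depend, and the sets of variables of the equations of $S$. A
\emph{region} is a union of at most three basic sets. There are
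$O((s+m)^3)$ regions, each of size at most some $W_0=O(\log(s+m))$.

We grow a Gaussian derivation, starting with the equations of $S$. For a
region $J$, let $\mathcal E_J$ be the span of the present lines whose
variables lie in $J$. Its dimension is at most $W_0+1$. Suppose that a
member of $\mathcal E_J$ has its variables in a region $J'$, but is not in
$\mathcal E_{J'}$. We then derive it by at most $W_0+1$ further lines
within $J$. This raises the dimension of $\mathcal E_{J'}$. The process
therefore stops after $O((s+m)^3W_0^2)$ lines, all of width at most $W_0$.

If some $\mathcal E_J$ contains $0=1$, we have the required refutation.
Assume that none does. We derive a contradiction.

\smallskip\noindent\emph{Averaging.}
If a function $f$ depends only on a region $J$, let $\pE f$ be its average
over the solutions of $\mathcal E_J$. Let $\zeta$ be a primitive complex
$p$-th root of unity, and $\ell$ a linear form with variables in $J$. The
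average of $\zeta^\ell$ is $\zeta^b$ if $\ell=b$ belongs to $\mathcal E_J$,
and is zero if there is no such $b$. By saturation, this does not depend on
$J$. Hence $\pE$ is well defined, and extends linearly to sums of such
functions. Moreover, $\pE1=1$, and $\pE(f\,m_C)=0$ whenever $C$ is a clause
of the formula and $f$ depends only on a basic set.

In the case of resolution, let $C$ be the resolvent of $C'$ and $C''$. Then
$0\leq m_C\leq m_{C'}+m_{C''}$, and the three functions depend on a single
region. By induction, $\pE m_C=0$ for every clause of the refutation. For
the empty clause this says $1=0$.

In the case of sum-of-squares, write $q_i=\sum_\ell c_\ell\zeta^\ell$,
where each $\ell$ has its variables in a basic set. Call $\ell$ and $\ell'$
equivalent if an equation $\ell-\ell'=b(\ell,\ell')$ belongs to some
$\mathcal E_J$. Any three forms lie in one region. This is therefore an
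equivalence relation, and within the class of $\ell_0$ we have
$b(\ell,\ell')=b(\ell,\ell_0)-b(\ell',\ell_0)$. Since $q_i$ is real,
\[
\pE q_i^2=\pE\,q_i\overline{q_i}
=\sum_{\mbox{\scriptsize classes }[\ell_0]}
\Big|\sum_{\ell\in[\ell_0]}c_\ell\,\zeta^{b(\ell,\ell_0)}\Big|^2\geq0 .
\]
Applying $\pE$ to~(\ref{sos}) gives $-1\geq0$.
\end{proof}

Theorem~\ref{gap} can now be transferred to $\Gamma$. The essential point
is that its upper bounds, as functions of $G$, do not depend on $c$ and
$\gamma$.

\begin{theorem}\label{main}
If $\Gamma$ does not have bounded width, GPS$(\Gamma,\kappa)$ is NP-hard
under polynomial-time many-one reductions, for every constant $\kappa$.
\end{theorem}

\begin{proof}
Let $A$ be an integer that bounds the hidden constants in
Lemma~\ref{lower}. We map $\varphi$ to the instance $I(S)$, where $S$ is the
folded system; its parameters $c$ and $\gamma$ are chosen below.

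The system $S$ has $m\leq G^5$ equations. If $\varphi$ is satisfiable,
Theorem~\ref{gap} and Lemma~\ref{upper} give a resolution refutation of
$F(I(S))$ of size $G^{11}2^{O(d)}$. Hence there is an integer $a\geq5$,
depending only on $\Gamma$ and the encoding, such that $N=G^a$ bounds the
size of both the formula and this refutation.

Let $f=\lceil a\kappa\rceil$, and choose $\gamma=A(f+1)$ and $c=4f+1$.
Suppose that $\varphi$ is unsatisfiable, and that $F(I(S))$ has a
resolution or sum-of-squares refutation of size $s\leq N^\kappa$. Then
$s+m\leq2G^f$. By Lemma~\ref{lower}, $S$ has a Gaussian refutation of width
at most $A(fd+1)\leq\gamma d$ and length at most $16A\,G^{4f}$. For large
$n$ this length is below $G^c/\omega$, contradicting Theorem~\ref{gap}.
\end{proof}

Together with the known behavior of languages of bounded width, this gives
the classification.

\begin{theorem}\label{dichotomy}
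Assume $\mathrm{P}\neq\mathrm{NP}$. Let $\Gamma$ be a finite language over a
finite domain, and let $\mathcal P$ be resolution, Sherali--Adams or
sum-of-squares. Then $\mathcal P$ is automatizable on the encoded instances
of $\Gamma$ if and only if $\Gamma$ has bounded width.
\end{theorem}

\begin{proof}
Let $\Gamma$ have bounded width, and run the $k$-consistency procedure on
an unsatisfiable instance. Each missing assignment is excluded by a clause.
This clause follows from clauses of the formula and earlier such clauses,
all on the bits of $k$ variables. It is thus derived in a constant number
of steps. A resolution refutation is found in polynomial time, and can be
translated into $\mathcal P$.

Let $\Gamma$ not have bounded width, and suppose that an algorithm
automatizes $\mathcal P$. For some constant $\kappa$, it outputs a
refutation within $N^\kappa$ steps on every formula of size at most $N$
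that has a resolution refutation of size at most $N$. It cannot do so on a
negative instance of GPS$(\Gamma,\kappa)$. Running it for $N^\kappa$ steps
and checking its output therefore solves that problem, which is NP-hard by
Theorem~\ref{main}.
\end{proof}

A prover that chooses each pair of clauses in polynomial time, and finishes
in polynomially many steps with respect to the optimum, is an automatizing
algorithm. This gives the following consequence for the problem of choice.

\begin{corollary}
Let $\Gamma$ not have bounded width. Unless $\mathrm{P}=\mathrm{NP}$, no
rule that chooses the next pair to resolve, in time polynomial in the
clauses generated so far, refutes the unsatisfiable instances of $\Gamma$ in
a number of steps polynomial in the size of the formula and of its optimal
refutation.
\end{corollary}

The language of the two equations $x+y+z=0$ and $x+y+z=1$ over $\F_2$ does
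not have bounded width.

\begin{corollary}
Automatizing resolution, Sherali--Adams or sum-of-squares is NP-hard on
3-XOR formulae.
\end{corollary}

\section{Conclusions}\label{concl}

For resolution, Sherali--Adams and sum-of-squares, proof search on a finite
constraint language is either polynomial or NP-hard. It is polynomial
exactly on the languages for which local consistency already finds a short
proof of every unsatisfiable instance. This boundary is not the one between
easy and hard satisfiability: linear equations lie on its hard side.

The closest earlier results are of two kinds. The first is the NP-hardness
of automatizing resolution on arbitrary formulae~\cite{am}. It was extended
to cutting planes~\cite{gkmp}, and to Nullstellensatz, polynomial calculus
and Sherali--Adams~\cite{dr21}; the latter paper left sum-of-squares open.
Theorem~\ref{main} imposes an arbitrary language without bounded width on
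the hard formulae. Its gap is an arbitrary polynomial, whereas the gap
in~\cite{am} is exponential. The second is the dichotomy for the worst-case
\emph{size} of proofs, by Atserias and Ochremiak~\cite{ao} and by Gr\"adel
et al.~\cite{ggpp}. The positive half of Theorem~\ref{dichotomy} is known
from these works and from~\cite{ad}; the negative half is the contribution
of this paper.

Several ideas in the proof come from elsewhere. Monotone satisfying
assignments were first related to proof size in~\cite{abmp}, and were used
again in~\cite{ar}. Expanding graphs were used to amplify gaps of this kind
by Umans~\cite{umans}. Substituting a structure into its own leaves to
multiply sizes also underlies the product of formulae in~\cite{libe}. The
one-way equations of Lemma~\ref{unfold} imitate Yao's secret sharing for
monotone circuits, and are analyzed by the expansion argument
of~\cite{bw}. Folding is a form of hardness condensation~\cite{razb}.
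Compressed linear systems with long narrow refutations appear
in~\cite{bn,glns,gmrs,dr25}; here the compression has to preserve the
length of the shortest refutation under any fixed multiple of the width.
Lemma~\ref{code} is the classical reconstruction of a sparse vector from
its power sums, carried out over a function field; compare~\cite{alrs}. To
our recollection, power sums serve a similar purpose in OpenAI's 2026 proof
of polynomial-factor hardness for the closest vector problem. Splitting
variables and restricting one half at random is a standard technique. The
functional $\pE$ is that of Grigoriev~\cite{grig} and
Schoenebeck~\cite{scho}, confined to the sets of variables that the
refutation uses.

Some questions remain open. The short refutations built here reuse derived
clauses, and we do not claim that they are regular. The results therefore
do not classify the languages on which DPLL or regular resolution are
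automatizable. It is also open whether the polynomial gap can be made
exponential for some language with tractable satisfiability, or whether
proof search takes only quasi-polynomial time on all such languages.

\end{document}
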